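# Macdonald positivity in superspace and for $m$-symmetric functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Macdonald positivity conjecture in superspace of Blondeau-Fournier, Desrosiers, Lapointe and Mathieu, and Lapointe's positivity conjecture for $m$-symmetric Macdonald polynomials. Both follow from one theorem: Macdonald polynomials with any number of antisymmetrized blocks pair positively with Schubert polynomials.

## 1. Introduction

Jack and Macdonald superpolynomials are obtained from nonsymmetric polynomials by antisymmetrizing some blocks of variables and symmetrizing the others. There is one antisymmetric block for $\mathcal N=1$ supersymmetry, and there are two for the $\mathcal N=2$ eigenfunctions of [ALM]. A central open problem of the theory is to extend Haiman's Macdonald positivity theorem [H1]. We prove two conjectured extensions. Definitions are in §2, and $\varphi$ is the plethysm $X\mapsto X/(1-t)$.

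**Theorem A** (conjectured in [BDLM1]). *For every superpartition $\Lambda$, the coefficients of $\varphi(J^{\rm super}_\Lambda)$ in the Schur superpolynomials lie in $\mathbb N[q,t]$.*

**Theorem B** (conjectured in [La]). *For every $m$-partition $\Lambda$, the coefficients of $\varphi(J_\Lambda)$ in the $m$-symmetric Schur functions lie in $\mathbb N[q,t]$.*

**Previous results.** For $m=0$ both statements are Haiman's theorem, so we assume $m\ge1$. Theorem A was known when the fermionic degree is large enough for the polynomials to factor [BLM]. Theorem B was recently proved at $t=1$ by Lapointe and Pena [LP1]. Bechtloff Weising and Orr [BWO] identified the $J_\Lambda$ with fixed-point classes of parabolic flag Hilbert schemes. A different nonsymmetric positivity conjecture [BHMPS] was disproved by Alexandersson [Al].

**Method.** We deduce both theorems from Theorem C in §2.4. Its proof has two new steps.

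1. We identify partially antisymmetrized Macdonald polynomials with specializations of wreath Macdonald polynomials (§§3–4). This supplies a module, namely a fibre of a Procesi bundle.
2. The character of this module gives positivity only on products of Schur functions, which is too weak. We use its Koszul homology to prove a Tor-vanishing theorem, which gives positivity on each Schubert polynomial (§5).

The main external inputs are the wreath Macdonald theorem of Bezrukavnikov–Finkelberg and Losev, and Watanabe's results on Kraśkiewicz–Pragacz modules.

## 2. Definitions and the main theorem

Let $\mathbb K=\mathbb Q(q,t)$, and let $\mathcal O\subset\mathbb K$ be the ring of functions regular at $(0,0)$. A Laurent polynomial in $\mathcal O$ is a polynomial. Write $A\doteq B$ if $A=q^at^bB$ with $a,b\in\mathbb Z$. A bar denotes $(q,t)\mapsto(q^{-1},t^{-1})$.

We use plethystic notation, with $X=x_1+x_2+\cdots$, $X_{>m}=\sum_{i>m}x_i$ and $\operatorname{Exp}=\sum_k h_k$. Put $R_m=\mathbb K[x_1,\dots,x_m]\otimes\operatorname{Sym}[X]$. The map $\varphi$ acts on the second factor only.

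### 2.1. Nonsymmetric Macdonald polynomials

We follow the conventions of [La]. In $N$ variables let $\omega f=f(qx_N,x_1,\dots,x_{N-1})$ and
$$T_i=t-\frac{tx_i-x_{i+1}}{x_i-x_{i+1}}(1-s_i),\qquad \mathcal Y_i=t^{i-N}T_i\cdots T_{N-1}\,\omega\, T_1^{-1}\cdots T_{i-1}^{-1}.$$
The $\mathcal Y_i$ commute, and $T_i\mathcal Y_{i+1}T_i=t\mathcal Y_i$. Modulo monomials whose exponents lie strictly between $\nu$ and $s_i\nu$,
$$T_ix^\nu\equiv\begin{cases}x^{s_i\nu}&\nu_i>\nu_{i+1},\\ tx^\nu&\nu_i=\nu_{i+1},\\ tx^{s_i\nu}+(t-1)x^\nu&\nu_i<\nu_{i+1}.\end{cases}\tag{1}$$
Define $H_\nu=x^\nu$ for weakly decreasing $\nu$, and $H_{s_i\nu}=T_iH_\nu$ when $\nu_i>\nu_{i+1}$. We write $\nu^+$ for the decreasing rearrangement of $\nu$.

An *$m$-partition* is a pair $\Lambda=(\mathbf a;\lambda)$ with $\mathbf a\in\mathbb N^m$ and $\lambda$ a partition. Its diagram is the Young diagram of $(\mathbf a,\lambda)^+$ with a circle labelled $i$ appended to a row of length $a_i$. Among rows of equal length, the circled ones come first, in increasing order of labels.

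The arm $a(s)$ of a box counts the boxes and circles to its right. The leg $l(s)$ counts the boxes below it and, if its row has circle $i$, the circles with label less than $i$ in its column. Put
$$c_\Lambda=\prod_{s}\bigl(1-q^{a(s)}t^{l(s)+1}\bigr).$$

For $\eta\in\mathbb N^N$ write $c_\eta=c_{(\eta;\emptyset)}$. If circle $i$ of $(\eta;\emptyset)$ is in row $k$, put $\xi_i(\eta)=q^{\eta_i}t^{1-k}$. This is the coefficient of $x^\eta$ in $\mathcal Y_ix^\eta$. The polynomial $E_\eta$ is the joint eigenvector with these eigenvalues in which $x^\eta$ has coefficient $1$. We use the following standard facts [Kn, Ma, La].

* **(E1)** Setting $x_N=0$ in $E_\eta$ gives $E_{(\eta_1,\dots,\eta_{N-1})}$ if $\eta_N=0$, and $0$ otherwise.
* **(E2)** If $\eta_i=\eta_{i+1}$, then $T_iE_\eta=tE_\eta$. If $\eta_i<\eta_{i+1}$ and $\varrho=\xi_{i+1}/\xi_i$, then
$$(T_i+1)E_\eta=t\Bigl(E_{s_i\eta}+\frac{1-\varrho/t}{1-\varrho}E_\eta\Bigr).$$
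* **(E3)** $E_\eta$ has coefficients in $\mathcal O$, and $E_\eta|_{q=0}=H_\eta$.
* **(E4)** $c_\eta E_\eta(1,t,\dots,t^{N-1})=t^{\sum_s l(s)}\prod_{(i,j)\in\eta^+}(1-q^jt^{N+1-i})$.

For $\epsilon\in\mathbb R^N$ put $|\nu|_\epsilon=\sum_i(\nu_i+\epsilon_i)^2$. We say that $f$ has *$\epsilon$-leading exponent* $\nu$ if $\nu$ is the unique maximizer of $|\cdot|_\epsilon$ among the exponents of $f$.

**Lemma 1.** *If $\epsilon_1>\dots>\epsilon_N>\epsilon_1-1$ and $v\in S_N$, then $T_v^{-1}E_\eta$ has $v^{-1}\epsilon$-leading exponent $v^{-1}\eta$.*

*Proof.* Suppose $0<\epsilon'_{i+1}-\epsilon'_i<1$. By (1), $s_iT_i$ is triangular for $|\cdot|_{\epsilon'}$ with nonzero diagonal. Hence $f$ has $\epsilon'$-leading exponent $\nu$ if and only if $T_if$ has $s_i\epsilon'$-leading exponent $s_i\nu$.

Apply this to the factors of $\mathcal Y_i$. The inverse Hecke operators move $\epsilon_i$ to the front, $\omega$ moves it to the end, and the remaining operators return it to position $i$. So $\mathcal Y_i$ is triangular for $|\cdot|_\epsilon$. A maximizing exponent $\nu$ of $E_\eta$ therefore satisfies $\xi(\nu)=\xi(\eta)$, which forces $\nu=\eta$. Now apply the first paragraph along a reduced word of $v$. ∎

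### 2.2. The $m$-symmetric theory

Let $\mathcal S_{m+1,N}=\sum_w T_w$, summed over the permutations of $\{m+1,\dots,N\}$. Let $n_j(\lambda)$ be the multiplicity of $j\geq1$ in $\lambda$, and let $[k]!$ be the $t$-factorial. The function $P_\Lambda\in R_m$ is defined by
$$P_\Lambda(x_1,\dots,x_N)=\frac{\mathcal S_{m+1,N}\,E_{(\mathbf a,0^k,\lambda^{\rm rev})}}{t^{e}\,[k]!\prod_j[n_j(\lambda)]!},$$
where $e$ counts the pairs of unequal entries of $(0^k,\lambda)$. The coefficient of $x^{(\mathbf a,\lambda)}$ in $P_\Lambda$ is $1$. The integral form is $J_\Lambda=c_\Lambda P_\Lambda$.

Put $\operatorname{Inv}\mathbf b=\#\{i<j:b_i<b_j\}$. Lapointe's scalar product $(\,,)$ makes the $H_{\mathbf b}s_\mu[X]$ orthogonal, with squared norm $t^{\operatorname{Inv}\mathbf b}$. For $\Omega=(\mathbf b;\mu)$ with $\mathbf b$ weakly decreasing, put
$$s^*_\Omega=\det\bigl(h_{\nu_i-i+j}[X+x_1+\dots+x_{k_i}]\bigr),\qquad \nu=(\mathbf b,\mu)^+,\tag{2}$$
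where $k_i$ counts the circles weakly above row $i$. Extend this by $s^*_{(s_i\mathbf b;\mu)}=T_is^*_{(\mathbf b;\mu)}$ for $b_i>b_{i+1}$. The $m$-symmetric Schur functions are defined by $(s_\Gamma,s^*_\Omega)=\delta_{\Gamma\Omega}t^{\operatorname{Inv}\mathbf b}$. Thus Theorem B concerns
$$K_{\Omega\Lambda}=t^{-\operatorname{Inv}\mathbf b}\,(\varphi J_\Lambda,s^*_\Omega).\tag{3}$$

**Lemma 2.** *(a) We have $P_\Lambda(x_1,\dots,x_N)=\sum_\zeta d_\zeta E_{(\mathbf a,\zeta)}$, summed over the rearrangements $\zeta$ of $(\lambda,0^k)$, with $d_\zeta\in\mathcal O$ and $d_\zeta(0,0)=1$.*

*(b) We have $J_\Lambda(1,t,t^2,\dots)\doteq1$.*

*Proof.* (a) Such an expansion exists by (E2). Lemma 1 gives $d_{(\lambda,0^k)}=1$. Since $T_iP_\Lambda=tP_\Lambda$ for $i>m$, (E2) shows that adjacent coefficients have ratio $(1-\varrho/t)/(1-\varrho)$. Here $\varrho$ is a monomial divisible by $qt$.

(b) Let $\eta=(\mathbf a,0^k,\lambda^{\rm rev})$ and $\ell=\ell(\lambda)$. The functions $T_if$ and $tf$ agree at $(1,t,\dots,t^{N-1})$, so (E4) gives
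$$P_\Lambda(1,\dots,t^{N-1})=t^{d}\,\frac{[k+\ell]!}{[k]!\prod_j[n_j(\lambda)]!}\cdot\frac{\prod_{(i,j)\in\eta^+}(1-q^jt^{N+1-i})}{c_\eta}.$$
The exponent $d$ is independent of $k$, because both $e$ and $\sum l(s)$ equal $k\ell$ plus a constant. Both sides are rational in $t^k$, and we set $t^k=0$.

The first fraction becomes $1/\prod_j(t;t)_{n_j(\lambda)}$. This accounts for the factors of $c_\Lambda$ from the last boxes of uncircled rows. In $c_\eta$, rows with label at most $m$ contribute as in $c_\Lambda$. In every other row, the first factor becomes $1$, and column $j\ge2$ gives the factor of $c_\Lambda$ in column $j-1$. The result is $t^d/c_\Lambda$. ∎

### 2.3. Antisymmetric blocks and superspace

Fix a composition $\mathbf m=(m_1,\dots,m_p)$ of $m$, which cuts $\{1,\dots,m\}$ into consecutive blocks. Write $i\sim j$ if $i<j$ and both lie in one block. Put
$$\partial f=\sum_{w\in S_{m_1}\times\dots\times S_{m_p}}w\Bigl(f\Big/\prod_{i\sim j}(x_j-x_i)\Bigr).$$
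Then $\partial T_i=-\partial$ when $i\sim i+1$. Call $\Lambda$ *strict* if $a_i<a_j$ whenever $i\sim j$. In that case put
$$f_\Lambda=\prod_{i\sim j}(1-t\xi_j/\xi_i),\qquad J^{\mathbf m}_\Lambda=\partial J_\Lambda/f_\Lambda,$$
where $\xi_i=\xi_i(\mathbf a,\lambda)$. The factor $1-t\xi_j/\xi_i$ is the factor of $c_\Lambda$ for the box in the row of circle $j$ and the column of circle $i$. So $J^{\mathbf m}_\Lambda$ has coefficients in $\mathcal O$.

For $\mathbf m=(m)$, strict $m$-partitions are the superpartitions of fermionic degree $m$. Identify a symmetric superpolynomial with its coefficient of $\theta_1\cdots\theta_m$, divided by $\prod_{i<j\le m}(x_i-x_j)$. The Macdonald superpolynomial is then $\partial P_\Lambda$ [BDLM2, §4]. Its integral form uses the hook factors of the boxes that do not have a circle in both their row and their column. Thus $J^{\rm super}_\Lambda=J^{(m)}_\Lambda$.

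The Schur superpolynomial is $s^{\rm super}_\Lambda=\partial P_\Lambda|_{q=t=0}$. The plethysm of [BDLM1] fixes the fermionic power sums, so it is $\varphi$.

### 2.4. The main theorem

Take variables $y_1,\dots,y_m$ and an alphabet $W$. Let $X_k$ and $Y_k$ be the sums of the $x_i$ and of the $y_i$ over block $k$. Put $V_k=Y_k+\dots+Y_p+W$ for $k\le p+1$, and
$$\begin{aligned}\mathcal K_{\mathbf m}&=\operatorname{Exp}\Bigl[\sum_{k\le p}X_k(V_k-tV_{k+1})+(1-t)X_{>m}W\Bigr]\\&=\operatorname{Exp}\Bigl[\sum_kX_kY_k+(1-t)\sum_{k<l}X_kY_l\Bigr]\operatorname{Exp}[(1-t)XW].\end{aligned}\tag{4}$$
Similar flagged alphabets underlie the nonsymmetric plethysm of [BHMPS].

The first factor on the last line is unitriangular in products of Schur polynomials. So $\mathcal K_{\mathbf m}$ defines a perfect pairing over $\mathcal O$, characterized by $\langle F,\mathcal K_{\mathbf m}\rangle=F$. It pairs block-symmetric elements of $R_m$ with block-symmetric elements of $\mathbb K[y]\otimes\operatorname{Sym}[W]$.

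In degree $n$, choose $L\ge2n$ and put
$$W=z_1+\dots+z_L,\qquad z_{L+i}=y_{m+1-i}.$$
Then $V_k=z_1+\dots+z_{L_k}$, where $L_k=L+m_k+\dots+m_p$. The second space has a basis of Schubert polynomials $\mathfrak S_w(z)$, where $w$ has length $n$ and descents in $\{L_1,\dots,L_{p+1}\}$. We call these $w$ *allowed*.

**Theorem C.** *Let $\Lambda$ be strict and $n=\deg J^{\mathbf m}_\Lambda$. Let $v\in S_m$, with $v=1$ unless $\mathbf m=1^m$. For every allowed $w$,*
$$\langle T_v^{-1}J^{\mathbf m}_\Lambda,\mathfrak S_w\rangle\in\mathbb N[q^{\pm1},t^{\pm1}].$$
*Its value at $q=t=1$ is the number of reduced words of $w$. If $v=1$, it lies in $\mathbb N[q,t]$.*

The case $\mathbf m=(1^k,m',m'')$ covers the two antisymmetric blocks of the $\mathcal N=2$ theory.

## 3. Reduction to finitely many variables

On the $y$-variables put
$$T'_i=\overline{T}_i^{\,-1}=t-\frac{ty_{i+1}-y_i}{y_{i+1}-y_i}(1-s_i),\qquad D=\prod_{i\sim j}(ty_j-y_i).$$

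**Lemma 3.** *With $T_i$ and $\partial$ acting on $x$, we have $T_i\mathcal K_{1^m}=T_i'\mathcal K_{1^m}$ for $i<m$, and $\partial\mathcal K_{1^m}=D\,\mathcal K_{\mathbf m}$.*

*Proof.* Up to a factor symmetric in $x_i,x_{i+1}$ and in $y_i,y_{i+1}$, the kernel is $(1-tx_iy_{i+1})(1-x_{i+1}y_i)$. Both operators multiply its constant and top-degree terms by $t$. Both send $tx_iy_{i+1}+x_{i+1}y_i$ to $tx_iy_i+tx_{i+1}y_{i+1}+(t-1)x_{i+1}y_i$. This proves the first identity.

Next, $\mathcal K_{1^m}=Q\,\mathcal K_{\mathbf m}$ with $Q=\prod_{i\sim j}(1-tx_iy_j)(1-x_jy_i)$. Each $x$-variable of block $k$ has degree less than $m_k$ in $Q$, so $\partial Q$ is independent of $x$. At $x_i=1/y_i$ only the identity permutation contributes to $\partial Q$, and it gives $D$. ∎

Fix $N>m+\ell(\lambda)$ and $\eta=(\mathbf a,\lambda,0,\dots,0)\in\mathbb N^N$. Extend $\mathbf m$ by blocks of size one to a composition $\tilde{\mathbf m}=(m_1,\dots,m_r)$ of $N$, so that $r>p$. In the variables $y_1,\dots,y_N$, with sum $Y$, put
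$$V_k=Y_k+\dots+Y_r+\frac{q}{1-q}Y\qquad(1\le k\le r+1).\tag{5}$$
Then $V_{r+1}=qV_1$. Let $\iota$ be the substitution $W\mapsto V_{p+1}$. It sends the alphabets $V_k$ of §2.4 to those of (5). Put
$$\mathcal K^q_{\tilde{\mathbf m}}=\operatorname{Exp}\Bigl[\sum_{k\le r}X_k(V_k-tV_{k+1})\Bigr],\qquad \Pi=\operatorname{Exp}[V_1]=\prod_i\frac1{(y_i;q)_\infty}.$$
These kernels are specializations of (4), so Lemma 3 applies to them. They are nondegenerate, being Cauchy kernels at $t=1$. The Cauchy identity of Mimachi and Noumi [MN] reads
$$\mathcal K^q_{1^N}=\sum_{\zeta\in\mathbb N^N}b_\zeta E_\zeta(x)\overline{E}_\zeta(y),\qquad b_\zeta\in\mathbb K^\times.\tag{6}$$
Define a functional on $\mathbb K[[y]]$, supported in degree $|\eta|$, by $\psi_\eta(\overline E_\zeta)=\delta_{\eta\zeta}/b_\eta$. Then $\psi_\eta(\mathcal K^q_{1^N})=E_\eta$.

**Lemma 4.** *We have $\psi_\eta(\iota\mathcal K_{1^m})=\gamma J_\Lambda$, where $\gamma\doteq\psi_\eta(\Pi)\doteq1/c_\eta$.*

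*Proof.* Take (6) in $N'>N$ variables and set the extra $y$'s to zero. Apply (E1). Setting the extra $x$'s to zero as well shows that $b_{(\zeta,0,\dots,0)}=b_\zeta$. Letting $N'\to\infty$ therefore gives
$$\psi_\eta\bigl(\mathcal K_{1^N}|_{W=qY/(1-q)}\bigr)=P_{(\eta;\emptyset)}.\tag{7}$$

Consider the idempotent $\mathcal S_{j+1,N'}/[N'-j]!$ on $R_{j+1}=R_j[x_{j+1}]$, restricted to $N'$ variables. It is $R_j$-linear and fixes $1$. For $d\ge1$ it sends $x_{j+1}^d$ to $h_d[(1-t)X_{>j}]/(1-t^{N'-j})$, by the one-row Hall–Littlewood formula [M1, III.2]. Setting $t^{N'}=0$ gives the $R_j$-linear map
$$\sigma_j:x_{j+1}^d\mapsto h_d[(1-t)X_{>j}].$$
By (E2), the composite of these idempotents for $j=N-1,\dots,m$ sends $P_{(\eta;\emptyset)}$ into $\mathbb KJ_\Lambda$ for every large $N'$. By rationality in $t^{N'}$, so does $\sigma_m\cdots\sigma_{N-1}$.

If we replace $W$ by $y_{j+1}+W$ in $\mathcal K_{1^j}$, then
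$$\mathcal K_{1^{j+1}}=\mathcal K_{1^j}\operatorname{Exp}\bigl[y_{j+1}(x_{j+1}-(1-t)X_{>j})\bigr].$$
Hence $\sigma_j\mathcal K_{1^{j+1}}=\mathcal K_{1^j}$. Applying $\sigma_m\cdots\sigma_{N-1}$ to (7) proves the identity for some $\gamma$.

Finally, the substitution $x_i=t^{i-1}$ turns these kernels into $\Pi$. Lemma 2(b) then gives $\gamma\doteq\psi_\eta(\Pi)$ and, from (7), $\psi_\eta(\Pi)\doteq1/c_\eta$. ∎

**Lemma 5.** *We have $\psi_\eta(D\Pi)\doteq f_\Lambda\,\psi_\eta(\Pi)$.*

*Proof.* Let $Z_i=\overline{\mathcal Y}_i^{\,-1}$ act on $y$. Then $Z_i\overline E_\zeta=\xi_i(\zeta)\overline E_\zeta$ and $T'_iZ_{i+1}T'_i=tZ_i$. Thus $T_i'$ commutes with polynomials in the $Z$'s that are symmetric in $Z_i,Z_{i+1}$. Also, $Z_i-tZ_{i+1}$ maps the $t$-eigenspace of $T_i'$ to its $(-1)$-eigenspace.

Since $\overline\omega^{-1}(g\Pi)=(1-y_1)(\overline\omega^{-1}g)\Pi$, the operator $\Pi^{-1}Z_i\Pi$ preserves polynomials and raises degree by at most one. (Such operators appear in the interpolation theory of Knop and Sahi.) Therefore
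$$\prod_{i\sim j}(Z_i-tZ_j)\,\Pi=g\Pi,$$
where $\deg g\le\deg D$ and $T_i'g=-g$ for $i\sim i+1$.

The last condition makes $g/D$ block-symmetric. A pole along $y_i=ty_j$ would force one along $y_j=ty_i$, which is impossible. Hence $g=CD$ for a constant $C$ independent of $\eta$. Applying $\psi_\eta$ gives
$$C\,\psi_\eta(D\Pi)\doteq f_\Lambda\,\psi_\eta(\Pi).$$

To find $C$, take for $\eta$ the composition with entries $0,1,\dots,m_k-1$ in each block $k$. Then $f_\Lambda=c_\eta$, so the right side is $\doteq1$ by Lemma 4. Lemmas 3 and 1 give $\psi_\eta(D\Pi)=\psi_\eta(D)=\partial E_\eta=1$. Thus $C\doteq1$. ∎

For block-symmetric $g(y_1,\dots,y_N)$ define
$$\chi(g)=(\gamma f_\Lambda)^{-1}\psi_\eta\bigl((T'_{v^{-1}})^{-1}Dg\bigr).$$
Recall that $v=1$ or $D=1$. Lemmas 3–5 give
$$\chi\circ\iota=\langle T_v^{-1}J_\Lambda^{\mathbf m},\,\cdot\,\rangle,\qquad \chi(\mathcal K^q_{\tilde{\mathbf m}})\in\mathbb K^\times\,\partial T_v^{-1}E_\eta,\qquad \chi(\Pi)\doteq1.\tag{8}$$

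## 4. Identification with a wreath Macdonald polynomial

### 4.1. The wreath Macdonald theorem

Let $G_n=(\mathbb Z/r)^n\rtimes S_n$. A $G_n$-module $M$ has weight spaces $M_{\mathbf i}$ for $\mathbf i\in(\mathbb Z/r)^n$. The irreducible modules $\rho_{\boldsymbol\mu}$ are indexed by $r$-partitions $\boldsymbol\mu=(\mu^{(1)},\dots,\mu^{(r)})$ of $n$, where $\mu^{(k)}$ belongs to weight $k$.

Consider the algebra $\mathbb C[\alpha_1,\beta_1,\dots,\alpha_n,\beta_n]\rtimes G_n$, in which $\alpha_j$ lowers $i_j$ by one and $\beta_j$ raises it. Give $\alpha_j$ degree $q_1$ and $\beta_j$ degree $q_2$. A finite-dimensional bigraded module $M$ defines a functional $\phi$ on symmetric functions in alphabets $U_k$, $k\in\mathbb Z/r$. It is supported in degree $n$, and
$$\phi\Bigl(\prod_ks_{\mu^{(k)}}[U_k]\Bigr)=\text{the bigraded multiplicity of }\rho_{\boldsymbol\mu}\text{ in }M.$$

Let $\delta_1,\dots,\delta_r\in\frac1r\mathbb Z$ be distinct modulo $\mathbb Z$. Order the $r$-partitions of $n$ by listing the numbers $\mu^{(k)}_i-i+\delta_k$, for all $k$ and $i\ge1$, in decreasing order and comparing partial sums. This is the dominance order on partitions with a fixed $r$-core, transported by the $r$-quotient and a permutation of its components.

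**Theorem W** (Bezrukavnikov–Finkelberg; Losev). *For each such order and each $r$-partition $\boldsymbol\lambda$ of $n$, there is a bigraded module $M$ that affords the regular representation of $G_n$ and satisfies:*

* **(W1)** *$\rho_{\boldsymbol\mu}$ occurs in the homology of the Koszul complex $\operatorname{Kos}(\alpha_1,\dots,\alpha_n;M)$ only if $\boldsymbol\mu\ge\boldsymbol\lambda$. In particular, $\phi(\prod_k s_{\mu^{(k)}}[U_k-q_1U_{k+1}])=0$ unless $\boldsymbol\mu\ge\boldsymbol\lambda$.*
* **(W2)** *$\phi(\prod_k s_{\mu^{(k)}}[U_k-q_2^{-1}U_{k+1}])=0$ unless $\boldsymbol\mu\le\boldsymbol\lambda$.*

Here $M$ is the fibre of a Procesi bundle $\mathcal P$ at a torus-fixed point of a cyclic quiver variety. Its character is Haiman's wreath Macdonald polynomial [H2].

When the $\delta_k$ are cyclically ordered modulo $\mathbb Z$, this is [BF, Theorem 1.1]. That case suffices for $v=1$, and hence for Theorem A. For the other orders, the bundles and their triangularity are due to Losev ([Lo1] and [Lo2, §5]); see also [OS, §1.2]. The geometric order on fixed points is refined by the order above ([Go, §7] and [Pr]). Conventions in these sources differ by duality and by linear characters of $G_n$, which does not affect the statement.

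The sources state (W1) in terms of the supports of the isotypic components of $\mathcal P/\sum\alpha_j\mathcal P$. This quotient has support of codimension $n$, so the Koszul complex resolves it. Away from the support of a component, the corresponding complex of vector bundles is exact, and hence exact on fibres. This gives (W1).

### 4.2. The identification

Put $\epsilon^0_i=(r-k)/r$ for $i$ in block $k$, and $\epsilon=v^{-1}\epsilon^0$. This vector is constant on blocks. Let $\delta_k=m_k+\epsilon_i$ for $i$ in block $k$.

Call $\boldsymbol\mu$ *admissible* if $\ell(\mu^{(k)})\le m_k$ for all $k$. In that case, let $\nu(\boldsymbol\mu)\in\mathbb N^N$ list the numbers $\mu^{(k)}_i+m_k-i$, for $i\le m_k$, increasingly in block $k$. There is a unique admissible $\boldsymbol\lambda$ with $\nu(\boldsymbol\lambda)=v^{-1}\eta$, and it has size $n$. Let $M$ and $\phi$ be given by Theorem W for this $\boldsymbol\lambda$.

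The $N$ largest numbers $\delta_k-i$ are exactly those with $i\le m_k$. So the sum of the $N$ largest numbers $\mu_i^{(k)}-i+\delta_k$ is at most $n+\sum_k\sum_{i\le m_k}(\delta_k-i)$, with equality exactly when $\boldsymbol\mu$ is admissible. Consequently
$$\boldsymbol\mu\ge\boldsymbol\lambda\ \Longrightarrow\ \boldsymbol\mu\text{ is admissible.}\tag{9}$$

Now set
$$q=q_1^r,\qquad t=(q_1q_2)^{-1},\qquad V_k=q_1^{k-1}U_k,\qquad Y_k=V_k-V_{k+1}.$$
The change of alphabets from the $V_k$ to the $Y_k$ is invertible, with inverse (5). By (W1) and (9), $\phi$ kills $\prod_k s_{\mu^{(k)}}[Y_k]$ for inadmissible $\boldsymbol\mu$. It therefore descends to block-symmetric polynomials in $y_1,\dots,y_N$.

**Proposition 6.** *We have $\chi=q_1^aq_2^b\,\phi$ for some integers $a,b$.*

*Proof.* For admissible $\boldsymbol\mu$, the $N$ largest numbers defining the order are the coordinates of $\nu(\boldsymbol\mu)+\epsilon$. By strict convexity, $c(\boldsymbol\mu)=|\nu(\boldsymbol\mu)|_\epsilon$ is strictly increasing for the order. Perturb $\epsilon^0$ to be strictly decreasing, slightly enough that this remains true in size $n$.

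Put $s_{\boldsymbol\mu}(x)=\prod_k s_{\mu^{(k)}}[X_k]$ and $F_{\boldsymbol\mu}=\partial T_v^{-1}E_{v\nu(\boldsymbol\mu)}$. Sorting an exponent increasingly within blocks does not increase $|\cdot|_\epsilon$. So Lemma 1 gives
$$F_{\boldsymbol\mu}\in\mathbb K^\times s_{\boldsymbol\mu}+\operatorname{span}\{s_{\boldsymbol\mu'}:c(\boldsymbol\mu')<c(\boldsymbol\mu)\}.\tag{10}$$

By Lemma 3, identity (6) remains true with each $E_\zeta$ replaced by $T_v^{-1}E_\zeta$. Apply $\partial$ in both $x$ and $y$. The left side becomes $(\partial D)\mathcal K^q_{\tilde{\mathbf m}}$, and the constant $\partial D$ is nonzero, as one sees at $t=1$. By (E2) and $\partial T_i=-\partial$, each $\partial T_v^{-1}E_\zeta$ is zero or a multiple of some $F_{\boldsymbol\mu}$. Hence
$$\mathcal K^q_{\tilde{\mathbf m}}=\sum_{\boldsymbol\mu}b'_{\boldsymbol\mu}F_{\boldsymbol\mu}(x)\overline F_{\boldsymbol\mu}(y).\tag{11}$$

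On the other hand, the ordinary Cauchy identity gives
$$\phi(\mathcal K^q_{\tilde{\mathbf m}})=\sum_{\boldsymbol\mu}s_{\boldsymbol\mu}(x)\,\phi\Bigl(\prod_k s_{\mu^{(k)}}[V_k-tV_{k+1}]\Bigr).$$
By (W2) and (10), this is a combination of $F_{\boldsymbol\lambda}$ and the $F_{\boldsymbol\mu}$ with $c(\boldsymbol\mu)<c(\boldsymbol\lambda)$. For the latter $\boldsymbol\mu$, (W1) and (10) give $\phi(\overline F_{\boldsymbol\mu})=0$. By (11), $\phi(\mathcal K^q_{\tilde{\mathbf m}})$ is therefore a multiple of $F_{\boldsymbol\lambda}=\partial T_v^{-1}E_\eta$.

The kernel is nondegenerate, so $\phi$ is a multiple of $\chi$ by (8). Finally, $\phi(\Pi)=\phi(h_n[U_1])$ is a monomial, because a linear character occurs once in the regular representation. Compare this with $\chi(\Pi)\doteq1$. ∎

## 5. Positivity on Schubert polynomials

### 5.1. A vanishing theorem

Let $\mathsf V_k=\mathbb C^{L_k}$, so that $\mathsf V_1\supset\dots\supset\mathsf V_{p+1}\supset\mathsf V_{p+2}=0$. Let $\mathfrak p$ be the associative algebra of endomorphisms preserving this flag, and let $P$ be its group of units. The $\mathsf V_k$ with $k\le p+1$ are the indecomposable projective $\mathfrak p$-modules. The maps between them are the multiples of inclusions.

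Let $\mathcal A=\mathfrak p^{\otimes n}\rtimes S_n$, let $e\in\mathbb CS_n$ be the symmetrizing idempotent, and put $\mathcal B=e\mathcal Ae=(\mathfrak p^{\otimes n})^{S_n}$. This algebra is spanned by the $g^{\otimes n}$ with $g\in P$. So $P$-subquotients of $\mathsf V_1^{\otimes n}$ are $\mathcal B$-modules.

For $\mathbf i\in\{1,\dots,p+1\}^n$, let $\mathsf P(\mathbf i)$ be the $\mathcal A$-module induced from $\mathsf V_{\mathbf i}=\mathsf V_{i_1}\otimes\dots\otimes\mathsf V_{i_n}$. These modules are projective generators, and $e\mathsf P(\mathbf i)=\mathsf V_{\mathbf i}$. The space $\operatorname{Hom}(\mathsf P(\mathbf i),\mathsf P(\mathbf j))$ has a basis indexed by the permutations $\sigma$ with $i_l\ge j_{\sigma(l)}$ for all $l$. The assignment
$$\mathsf P(\mathbf i)\mapsto M_{\mathbf i},\qquad \sigma\mapsto\sigma\prod_l\alpha_l^{\,i_l-j_{\sigma(l)}}$$
is an additive functor, so it equals $\Phi\otimes_{\mathcal A}-$ for a right $\mathcal A$-module $\Phi$. Multiply the degrees in $M_{\mathbf i}$ by $q_1^{\sum_l(i_l-1)}$. All these maps then preserve degree, so $\Phi$ is bigraded.

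For a finite-dimensional $\mathcal B$-module $\mathsf E$, put $\mathcal T_d(\mathsf E)=\operatorname{Tor}^{\mathcal B}_d(\Phi e,\mathsf E)$.

**Proposition 7.** *We have $\mathcal T_d=0$ for $d>n$, and $\mathcal T_d(\mathsf V_{\mathbf i})=0$ for $d>0$. Moreover,*
$$\sum_d(-1)^d\dim_{q_1,q_2}\mathcal T_d(\mathsf E)=\phi(\iota\operatorname{ch}\mathsf E).$$

*Proof.* For a $(p+1)$-partition $\boldsymbol\mu$ of $n$, let $\mathsf P_{\boldsymbol\mu}$ be the $\mathcal A$-module induced from the $\mathfrak p^{\otimes n}\rtimes\prod_k S_{|\mu^{(k)}|}$-module
$$\bigotimes_k\bigl(\mathsf V_k^{\otimes|\mu^{(k)}|}\otimes\operatorname{Specht}_{\mu^{(k)}}\bigr).$$
It is projective. Define $\mathsf L_{\boldsymbol\mu}$ in the same way with $\mathsf V_k/\mathsf V_{k+1}$ in place of $\mathsf V_k$. The $\mathsf L_{\boldsymbol\mu}$ are the simple $\mathcal A$-modules. In terms of Schur functors,
$$e\mathsf L_{\boldsymbol\mu}=\bigotimes_k\mathbb S_{\mu^{(k)}}(\mathsf V_k/\mathsf V_{k+1}).$$

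*Claim: if $e\mathsf L_{\boldsymbol\mu}=0$, then $\operatorname{Tor}_*^{\mathcal A}(\Phi,\mathsf L_{\boldsymbol\mu})=0$.*

Since $L\ge n$, the hypothesis says that $\ell(\mu^{(k)})>m_k$ for some $k\le p$. So the $r$-partition $\boldsymbol\nu=(\mu^{(1)},\dots,\mu^{(p)},\emptyset,\dots,\emptyset)$ is inadmissible. Let $j$ be its size.

Replace each factor $\mathsf V_k/\mathsf V_{k+1}$ with $k\le p$ by the complex $\mathsf V_{k+1}\to\mathsf V_k$. This gives a projective resolution of $\mathsf L_{\boldsymbol\mu}$ of length at most $n$. Tensoring it with $\Phi$ gives a direct summand of
$$C=\operatorname{Hom}_{G_j}\bigl(\rho_{\boldsymbol\nu},\operatorname{Kos}(\alpha_1,\dots,\alpha_j;M)\bigr).$$

The operators $\alpha_{j+1},\dots,\alpha_n$ are commuting nilpotent endomorphisms of $C$. Their iterated cone is
$$\operatorname{Hom}_{G_j}\bigl(\rho_{\boldsymbol\nu},\operatorname{Kos}(\alpha_1,\dots,\alpha_n;M)\bigr).$$
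By (W1) and (9), the homology of the full Koszul complex contains only admissible representations. Restriction to $G_j$ only removes boxes, so this iterated cone is acyclic. If the cone of a nilpotent endomorphism is acyclic, that endomorphism is invertible on homology, so the homology vanishes. Hence $C$ is acyclic, which proves the claim.

For a finite-dimensional $\mathcal A$-module $\mathsf N$, the homology of the cone of $\mathcal Ae\otimes^{\mathbf L}_{\mathcal B}e\mathsf N\to\mathsf N$ is killed by $e$. By the claim, $\Phi\otimes^{\mathbf L}_{\mathcal A}-$ kills this cone. Therefore
$$\mathcal T_d(e\mathsf N)=\operatorname{Tor}_d^{\mathcal A}(\Phi,\mathsf N).$$
Every $\mathcal B$-module has the form $e\mathsf N$. The resolution above exists for every simple module, so $\mathcal A$ has global dimension at most $n$. This gives the first vanishing statement. The second follows by taking $\mathsf N=\mathsf P(\mathbf i)$.

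The nonzero $e\mathsf L_{\boldsymbol\mu}$ have linearly independent characters, so the Euler characteristic is a linear function of $\operatorname{ch}\mathsf E$. By construction it agrees with $\phi\circ\iota$ on the characters $\operatorname{ch}e\mathsf P_{\boldsymbol\mu}=\prod_ks_{\mu^{(k)}}[V_k]$, and these span. ∎

### 5.2. Kraśkiewicz–Pragacz modules

Let $\mathfrak b$ be the Lie algebra of upper triangular matrices of a sufficiently large size, with standard basis vectors $u_i$. For a permutation $w$ put $C_j=\{i<j:w(i)>w(j)\}$. The *KP module* $\mathsf S_w$ is the $\mathfrak b$-submodule of
$$\mathsf T_w=\bigotimes_j{\textstyle\bigwedge^{|C_j|}}\,\mathbb C^{j-1}$$
generated by $\bigotimes_j\bigwedge_{i\in C_j}u_i$. Its character is $\mathfrak S_w$ [KP]. Call a module *filtered* if it has a filtration by KP modules. Watanabe [Wa, §§2–4] proved:

* tensor products and direct summands of filtered modules are filtered;
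* $\mathsf S_w$ embeds in $\mathsf T_w$ with filtered cokernel.

This embedding is the inclusion up to a scalar, because the weight of the generator has multiplicity one in $\mathsf T_w$. Indeed, among all sets of pairs $i<j$, the inversion set uniquely maximizes $\sum(w(i)-w(j))$.

**Lemma 8.** *For allowed $w$ there is an exact sequence of $P$-modules*
$$0\to\mathsf S_w\to\mathsf T\to\mathsf Q\to0,$$
*where $\mathsf T$ is a direct summand of some $\mathsf V_{\mathbf i}$ and $\mathsf Q$ has a filtration by modules $\mathsf S_{w'}$ with $w'$ allowed.*

*Proof.* If $C_j\neq\emptyset$, let $d(j)$ be the largest descent of $w$ below $j$. Then $C_j\subset\{1,\dots,d(j)\}$. Hence
$$\mathsf S_w\subset\mathsf T:=\bigotimes_j{\textstyle\bigwedge^{|C_j|}}\,\mathbb C^{d(j)}\subset\mathsf T_w.$$
The module $\mathsf T$ is a summand of some $\mathsf V_{\mathbf i}$. It is filtered, since each $\mathsf V_k$ is a KP module.

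Put $\mathsf Q=\mathsf T/\mathsf S_w$. The quotient of $\mathsf T\oplus\mathsf T_w$ by the diagonal copy of $\mathsf S_w$ is an extension of $\mathsf T_w/\mathsf S_w$ by $\mathsf T$, so it is filtered. The map $(a,b)\mapsto(a,b-a)$ identifies this quotient with $\mathsf Q\oplus\mathsf T_w$. Thus $\mathsf Q$ is filtered. Its character is block-symmetric, so only allowed $w'$ occur.

It remains to check $P$-stability. Let $\mathsf N'$ be a $\mathfrak b$-submodule of a $P$-module, and suppose its character is block-symmetric. Fix a simple root $\mathfrak{sl}_2$ of the Levi subgroup. The $k$-th power of its raising operator is injective from weight $-k$ to weight $k$ of $\mathsf N'$, hence bijective. By the Lefschetz decomposition, $\mathsf N'$ is an $\mathfrak{sl}_2$-submodule. So $\mathsf S_w$ and all steps of the filtration are $P$-stable. Finally, $\mathfrak b$-maps between $P$-modules are $P$-maps. ∎

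### 5.3. Proof of Theorem C

By Proposition 7 and Lemma 8, $\mathcal T_d(\mathsf S_w)\cong\mathcal T_{d+1}(\mathsf Q)$ for $d\ge1$. Descending induction on $d$, starting from $d>n$, gives $\mathcal T_d(\mathsf S_w)=0$ for all $d\ge1$ and all allowed $w$. By (8) and Propositions 6 and 7,
$$\langle T_v^{-1}J^{\mathbf m}_\Lambda,\mathfrak S_w\rangle=q_1^aq_2^b\,\dim_{q_1,q_2}\bigl(\Phi e\otimes_{\mathcal B}\mathsf S_w\bigr).$$
This lies in $\mathbb N[q_1^{\pm1},q_2^{\pm1}]\cap\mathbb K=\mathbb N[q^{\pm1},t^{\pm1}]$. If $v=1$, it also lies in $\mathcal O$, hence in $\mathbb N[q,t]$.

At $q_1=q_2=1$, the functional $\phi\circ\iota$ sends $\prod_k s_{\mu^{(k)}}[V_k]$ to $\dim\rho_{\boldsymbol\mu}$. This is the coefficient of $z_1\cdots z_n$ in that product. So the value on $\mathfrak S_w$ is also its coefficient of $z_1\cdots z_n$. As $L\ge2n$, every letter in a reduced word of $w$ exceeds $n$. By the Billey–Jockusch–Stanley formula, that coefficient counts all reduced words of $w$. ∎

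## 6. Proof of Theorem A

Let $\kappa_\gamma$ be the key polynomials and $\hat\kappa_\gamma=H_\gamma|_{t=0}$ the Demazure atoms. Their connection with the Schur bases considered here appears in [JL, LP2]. We use three classical facts.

* **(K1)** If $\gamma_i>\gamma_{i+1}$, the $i$-th Demazure operator sends $\kappa_\gamma$ to $\kappa_{s_i\gamma}$. Otherwise $\kappa_\gamma$ is symmetric in $z_i,z_{i+1}$. Also $s_\mu=\kappa_{\mu^{\rm rev}}=\sum_{\zeta^+=\mu}\hat\kappa_\zeta$.
* **(K2)** We have $\prod_{i+j\le N+1}(1-x_iz_j)^{-1}=\sum_{\zeta\in\mathbb N^N}\hat\kappa_\zeta(x)\kappa_{\zeta^{\rm rev}}(z)$ [Las].
* **(K3)** A composition $\gamma$ that weakly increases and then weakly decreases is the code of a vexillary permutation $w$, and $\kappa_\gamma=\mathfrak S_w$. This polynomial enumerates the semistandard tableaux of shape $\gamma^+$ in which rows of length $d$ have entries at most $\max\{j:\gamma_j\ge d\}$ ([M2, (1.32), (4.9)] and [RS]).

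Take $\mathbf m=(m)$, and use (K2) with $N=m+L$. Apply the longest Demazure operator in $z_1,\dots,z_L$. The factors with $i\le m$ are symmetric in these variables. The other factors form the kernel (K2) in $L$ variables, which becomes the ordinary Cauchy kernel by (K1). So the left side becomes $\mathcal K_{1^m}|_{t=0}$. By Lemma 2(a) and (E3),
$$\mathcal K_{1^m}|_{t=0}=\sum_{\Omega=(\mathbf b;\mu)}P_\Omega|_{q=t=0}\;\kappa_{(\mu^{\rm rev},\mathbf b^{\rm rev})}(z),$$
where $\mu$ is padded with zeros to length $L$.

Apply $\partial$ in $x$ and in $y$. The left side becomes $\mathcal K_{(m)}|_{t=0}$ by Lemma 3, since $\partial D=1$ at $t=0$. On the right, only strictly increasing $\mathbf b$ survive, by (K1). For these, the key polynomial is a Schubert polynomial by (K3).

In the $z$-variables, $\partial$ is the longest divided difference in $z_{L+1},\dots,z_{L+m}$. It sends this Schubert polynomial to another one, $\mathfrak S_{w(\Omega)}$. The latter is block-symmetric, so $w(\Omega)$ is allowed.

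Formula (4) gives $\varphi\mathcal K_{(m)}=\mathcal K_{(m)}|_{t=0}$. In degree $n$ nothing is lost by using $L$ symmetric variables, so in that degree
$$\varphi\mathcal K_{(m)}=\sum_\Omega s^{\rm super}_\Omega\,\mathfrak S_{w(\Omega)}.$$
Pairing with $J^{(m)}_\Lambda$ yields
$$\varphi(J^{\rm super}_\Lambda)=\sum_\Omega\langle J^{(m)}_\Lambda,\mathfrak S_{w(\Omega)}\rangle\,s^{\rm super}_\Omega.$$
By Theorem C, these coefficients lie in $\mathbb N[q,t]$. At $q=t=1$ they count the reduced words of $w(\Omega)$. ∎

## 7. Proof of Theorem B

Take $\mathbf m=1^m$. We first describe Lapointe's product using the Hecke algebra of $S_m$. Let $\tau$ be its trace, so that $\tau(T_uT_{u'})=t^{\ell(u)}\delta_{uu',1}$, and put $T_u^*=T_{u^{-1}}$. For weakly decreasing $\mathbf c$,
$$(h_1x^{\mathbf c},h_2x^{\mathbf c})=\tau\Bigl(h_1^*h_2\sum_{w\mathbf c=\mathbf c}T_w\Bigr),$$
as one checks on minimal coset representatives. Different $\mathbf c$ generate orthogonal submodules. It follows that each $T_i$ is self-adjoint. Since $\tau$ is a trace, it also follows that
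$$(H_{\mathbf c},T_uH_{\mathbf d})\in t^{\ell(u)}\mathbb Z[t]\qquad\text{for all }\mathbf c,\mathbf d,u.\tag{12}$$

For $G\in R_m$, define $G^\vee$ by $x_i\mapsto y_{m+1-i}=z_{L+i}$ in the first tensor factor and $X\mapsto W$ in the second. The next lemma is a form of a Hall–Littlewood Cauchy identity of Concha and Lapointe [CL].

**Lemma 9.** *For $F,G\in R_m$ we have $\langle F,G^\vee\rangle=t^{-\binom m2}(\varphi F,T_{w_0}G)$, where $w_0$ is the longest element of $S_m$.*

*Proof.* By (4), both sides are tensor products of forms, and they agree on the symmetric-function factor. On $\mathbb K[x_1,\dots,x_m]$, both satisfy $B(T_iF,G)=B(F,T_{m-i}G)$; for the left side this is Lemma 3. So it suffices to take $F=H_{\mathbf b}$ and $G=x^{\mathbf c}$ with $\mathbf c$ weakly decreasing. The right side is then $\delta_{\mathbf b,\mathbf c^{\rm rev}}$.

Write $\trianglerighteq$ for the order on compositions by partial sums. Inverting the unitriangular kernel (4) shows that $\langle x^\gamma,y^\beta\rangle$ vanishes unless $\beta\trianglerighteq\gamma$, and equals $1$ for $\beta=\gamma$. By (1), $H_{\mathbf b}$ is $x^{\mathbf b}$ plus monomials $x^\gamma$ with $\gamma^+\triangleleft\mathbf b^+$.

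Now $\mathbf c^{\rm rev}\trianglerighteq\gamma$ implies $\gamma^+\trianglerighteq\mathbf c$, with equality only for $\gamma=\mathbf c^{\rm rev}$. So $\langle H_{\mathbf b},y^{\mathbf c^{\rm rev}}\rangle$ vanishes unless $\mathbf b^+\trianglerighteq\mathbf c$. It equals $\delta_{\mathbf b,\mathbf c^{\rm rev}}$ when $\mathbf b^+=\mathbf c$.

Finally, write $H_{\mathbf b}=T_ux^{\mathbf b^+}$ and move $T_u$ across the pairing. A nonzero value then requires some $\beta\trianglerighteq\mathbf b^+$ with $\beta^+\trianglelefteq\mathbf c$. This forces $\mathbf c\trianglerighteq\mathbf b^+$, which completes the proof. ∎

Let $\Omega=(\mathbf b;\mu)$ and $\Omega^+=(\mathbf b^+;\mu)$. By (2) and the flagged Jacobi–Trudi identity, $(s^*_{\Omega^+})^\vee$ enumerates the tableaux whose row $i$ is bounded by $L+k_i$.

We have $k_{i+1}\le k_i+1$, and columns increase strictly. So among the rows of a given length $d$, only the last bound matters. That bound is $L+\#\{j:b_j\ge d\}$. By (K3),
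$$(s^*_{\Omega^+})^\vee=\mathfrak S_w,\qquad\operatorname{code}(w)=(\mu^{\rm rev},\mathbf b^+),$$
with $\mu$ padded to length $L$. This $w$ is allowed.

We have $s^*_\Omega=T_us^*_{\Omega^+}$ with $\ell(u)=\operatorname{Inv}\mathbf b$. Put $v=uw_0$, so that $T_{w_0}=T_{u^{-1}}T_v$. By (3), self-adjointness and Lemma 9,
$$K_{\Omega\Lambda}=t^{\binom m2-\ell(u)}\langle T_{w_0}^{-1}T_{u^{-1}}J_\Lambda,\mathfrak S_w\rangle=t^{\ell(v)}\langle T_v^{-1}J_\Lambda,\mathfrak S_w\rangle.$$
Theorem C gives $K_{\Omega\Lambda}\in\mathbb N[q^{\pm1},t^{\pm1}]$.

Both $\varphi J_\Lambda$ and $s^*_{\Omega^+}$ are $\mathcal O$-combinations of the $H_{\mathbf c}s_\nu[X]$. So (3) and (12) give $K_{\Omega\Lambda}\in\mathcal O$. Therefore $K_{\Omega\Lambda}\in\mathbb N[q,t]$. ∎
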